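\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\OO}{{\cal O}}
\newcommand{\Ot}{\tilde{\cal O}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{An $\Ot(n\sqrt m)$-time {\sc Maximum-Weight Matching} algorithm on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm for {\sc Maximum-Weight Matching} on arbitrary graphs with $n$ vertices, $m$ edges and integer weights of absolute value at most $W$. It is always correct, and it runs in expected $\OO(n\sqrt m\log^{\OO(1)}(nW))$-time. Up to logarithmic factors, this improves by a factor $\sqrt{m/n}$ on the scaling algorithms of [Gabow and Tarjan, JACM'91] and [Duan et al., TALG'18]. The gain is polynomial as soon as $m\ge n^{1+\Omega(1)}$, and the running time is quasi linear on dense graphs. In particular, it settles the dense case of a question of [Ducoffe and Popa, 2018] about weighted matchings in bounded split-width graphs.

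Scaling algorithms read all the edges in each of about $\sqrt n$ phases. We read them in only $\Ot(n/\sqrt m)$ phases, and we run all the other searches on subgraphs with $\Ot(n)$ edges on average. The difficulty is to keep the dual solution feasible on the edges that these searches do not see. We show that this can be done by letting no slack decrease much. Under this restriction, all the significant changes of the dual can be described with $\Ot(n)$ bits, apart from exceptions caused by small blossoms. A small random sample of the edges is then enough to control the others.
\end{abstract}

\section{Introduction}\label{sec:intro}

The {\sc Maximum-Weight Matching} problem asks for a set of pairwise disjoint edges of largest total weight. It has been a central problem of combinatorial optimization since Edmonds solved it in polynomial time~\cite{Edm65}. For integer weights, the bound to beat has been $\Ot(m\sqrt n)$ since 1991~\cite{GT91,DPS18}.

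Ducoffe and Popa~\cite{DP18} solved the unweighted $b$-{\sc Matching} problem in quasi linear time on bounded split-width graphs, and they asked whether the same can be done with weights. This question is less special than it looks. Complete graphs have split-width two, and any instance can be completed with edges of weight zero. So a positive answer requires an $\Ot(n^2)$-time algorithm for {\sc Maximum-Weight Matching} on {\em all} graphs. We obtain such an algorithm as the dense case of a bound that holds at every density.

\subsection{Related work}

The fastest implementation of Edmonds' algorithm runs in $\OO(nm+n^2\log n)$-time~\cite{Gab18}. Weight scaling was introduced for general graphs by Gabow~\cite{Gab85} and improved by Gabow and Tarjan~\cite{GT91}. Duan, Pettie and Su~\cite{DPS18} brought it to $\OO(m\sqrt n\log(nW))$. Other algorithms are faster for very small weights, but they depend linearly on $W$~\cite{CGS15,Pet12}.

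\paragraph{\sc Bipartite and Unweighted Graphs.}
On bipartite graphs, interior point methods give the bounds $\Ot(m+n^{3/2})$~\cite{BLN20} and $m^{1+o(1)}$~\cite{CKL22}, and there is a combinatorial $n^{2+o(1)}$-time algorithm~\cite{HJS26}. For unweighted general graphs, the $\OO(m\sqrt n)$ bound of~\cite{MV80} was recently improved to $n^{2+o(1)}$ by Li, Li and Zhang~\cite{LLZ26}, and a preprint of OpenAI~\cite{Ope26} gives $m^{1+o(1)}$. We use none of these results.

\paragraph{\sc Parameterized Algorithms.}
Unweighted matchings have been studied under modular-width~\cite{CDP18}, split-width~\cite{DP18} and clique-width~\cite{Duc22}. These algorithms use the fact that the edges of a join are interchangeable, which is false with weights. For weighted matchings, fast algorithms are known under parameters that force sparsity, such as tree-depth~\cite{IOO18}.

\paragraph{\sc Borrowed Ideas.}
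Our outer loop follows~\cite{DPS18}: large blossoms are liquidated, small ones are solved again, and a few vertices are set aside until the end. Heavy paths and shells of old blossoms come from~\cite{Gab85,GT91}. The work closest to our sampling is~\cite{LLZ26}, which also searches for augmenting paths in a sampled subgraph and treats large blossoms separately. It deals with unweighted graphs and relies on expander decompositions. Doubling the sampling rate of violated constraints goes back to Clarkson~\cite{Cla95}, and it was used for approximate matchings in~\cite{Ass24}. We also use ball growing, as in~\cite{Awe85}.

\subsection{Contributions}

One scale of the algorithm halves the duality gap. Its work is divided according to the number $k$ of vertices that remain to be matched.
\begin{itemize}
\item While $k>\sqrt m$, we run the phases of~\cite{GT91} on the whole graph. About $n/\sqrt m$ phases are enough.
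\item The last $\Ot(n/\sqrt m)$ vertices are set aside. Each of them eventually costs one search in the whole graph.
\item In between, both methods are too slow. We use $\Ot(\sqrt m)$ searches, each on a subgraph with $\Ot(n)$ edges on average.
\end{itemize}

\paragraph{Our approach.}
In the middle range, each search may consume only a tiny fraction of the slack of each edge that it sees. It either finds a cheap augmenting path or improves the dual. A data structure, the {\em guard}, chooses the subgraphs so that the unseen edges also keep most of their slack. Slacks are then almost monotone, and we deduce from a combinatorial lemma that the guard only needs to inspect $\Ot(m)$ edges in total. Blossoms cause two difficulties. They can hide changes from the guard, in which case the guard liquidates them at a small cost. They also stop being connected by tight edges after each step, and we show how to repair this in quasi linear time.

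\paragraph{\sc Results.}
Our main result is that {\sc Maximum-Weight Matching} can be solved in expected $\Ot(n\sqrt m)$-time (Theorem~\ref{thm:main}). The same bound follows for minimum-weight perfect matchings, and for shortest paths in undirected graphs with negative weights (Corollary~\ref{cor:main}). We make no attempt to optimize the logarithmic factors, which are large. The question of~\cite{DP18} remains open for sparse graphs and for large capacities.

\bigskip
Section~\ref{sec:prelim} contains the notation and the two classical procedures that we use. The guard is constructed in Section~\ref{sec:guard}, and the matching algorithm in Section~\ref{sec:algo}. Section~\ref{sec:ccl} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

The input graph is simple. We write $m$ for the larger of $n$ and the number of edges. We fix a power of two $\lambda=\Theta(\log(nW))$ that exceeds a sufficiently large constant times $\log(nW)$. It keeps its value in recursive calls, and $\Ot$ hides factors $\lambda^{\OO(1)}$. Let $\gamma=2^{-\lambda^2}$. All our numbers have $\lambda^{\OO(1)}$ bits and, between two steps, weights and dual values are multiples of $\gamma$.

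\begin{center}
\fbox{\begin{minipage}{.95\linewidth}
\begin{problem}[\textsc{Maximum-Weight Matching}]\
\begin{description}
\item[Input:] A graph $G=(V,E)$; weights $w:E\to\{-W,\ldots,W\}$.
\item[Output:] A matching $M$ whose weight $w(M)$ has the maximum value $\OPT$.
\end{description}
\end{problem}
\end{minipage}}
\end{center}

\subsection*{Dual solutions}

A {\em dual} consists of values $y_v\ge0$ for the vertices, and of values $z_B>0$ for the sets $B$ of a laminar family of odd sets of size at least three. A set is dropped when its value reaches zero. The {\em load} of a pair $uv$ is $y_u+y_v+2\sum_{B\supseteq\{u,v\}}z_B$. The {\em slack} $\sigma(e)$ of an edge is its load minus its weight, and $e$ is {\em tight} if $\sigma(e)=0$. The dual is {\em feasible} if no slack is negative. Let $\val=\sum_v y_v+\sum_B z_B(|B|-1)$. For every matching $N$,
\begin{equation}\label{eq:id}
\val-w(N)=\sum_{e\in N}\sigma(e)+\sum_{v\text{ free in }N}y_v+\sum_B z_B\bigl(|B|-1-2|N\cap E(B)|\bigr).
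\end{equation}
So $\val\ge\OPT$ for every feasible dual. A matching {\em respects} the dual if it has $(|B|-1)/2$ edges in every set $B$.

\begin{definition}
A {\em state} consists of a feasible dual, a matching $M$ that respects it, and a set $A$ of free vertices, called {\em active}. Its {\em error} is
$\Gamma=\sum_{e\in M}\sigma(e)+\sum_{v\text{ free},\,v\notin A}y_v$.
\end{definition}

By~\eqref{eq:id}, every state satisfies
\begin{equation}\label{eq:state}
\val-w(M)=\Gamma+y(A).
\end{equation}
A {\em relaxation} is a change of the dual that lowers no load, lowers no $y_v$, and creates no set. Its {\em cost} is the increase of $\val$. By~\eqref{eq:state}, it raises the error of a state by at most its cost. Besides raising some $y_v$, we use two relaxations.
\begin{itemize}
\item{\bf Liquidation.} Subtract $\delta\le z_B$ from $z_B$, and add $\delta$ to $y_v$ for all $v\in B$. The cost is $\delta$. The load rises by $\delta$ on the pairs separated by $B$, and is unchanged on the others.
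\item{\bf Rounding to $\delta$.} Round every $y_v$, and every sum $Z_B=\sum_{B'\supseteq B}z_{B'}$, up to a multiple of $\delta$. Each load rises by at most $4\delta$. The cost is at most $2n\delta$, because $\sum_B z_B(|B|-1)$ is a combination of the $Z_B$ with nonnegative coefficients that sum to at most $n$.
\end{itemize}

\paragraph{\sc The tree of a dual.}
The laminar family, with an extra root, forms a tree $\cal T$. The edge from $B$ to its parent has length $z_B$. A vertex is located at the smallest set that contains it, or at the root. Let $d$ be the distance in $\cal T$, and let $\hat y_v=y_v+\sum_{B\ni v}z_B$. Then
\begin{equation}\label{eq:tree}
\sigma(uv)=\hat y_u+\hat y_v-d(u,v)-w(uv).
\end{equation}
A liquidation shortens an edge of $\cal T$ and leaves $\hat y$ unchanged.

\subsection*{Searching for augmenting paths}

A single vertex is a {\em blossom}, and so is the union of an odd number of disjoint blossoms that are joined in a cycle. The edges of all the cycles used form its {\em certificate}. A dual is {\em structured} if its sets belong to one nested family of blossoms whose certificates consist of tight edges.

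\begin{lemma}[Edmonds' search,~\cite{Edm65,GMG86,Gab18}]\label{lem:search}
Suppose we are given a structured feasible dual, a matching of tight edges that respects it, $k$ free vertices called roots, a time limit, and optionally lower bounds $\ell_v\le y_v$. The search first rematches the blossoms along their certificates, keeping the same free vertices. It then labels maximal blossoms as outer or inner while time passes. Per unit of time, $y_v$ falls by $1$ on outer vertices and rises by $1$ on inner vertices, and $z_B$ rises by $1$ on outer maximal blossoms and falls by $1$ on inner ones. The search takes $\Ot(m)$-time, needs one more bit of precision, and has the following properties.
\begin{enumerate}
\item The dual stays feasible and structured. The matching stays tight and respects it. The roots are always outer, no other free vertex is labelled, and $\val$ falls at rate $k$.
\item Outside the blossoms of the roots, a vertex gets its first label only when a tight edge joins an outer vertex to its blossom, or to the blossom matched with it. Only labelled blossoms are merged or expanded.
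\item The search stops at the time limit, unless a tight augmenting path from a root appears earlier, or an outer vertex $v$ reaches $y_v=\ell_v$. In these two cases, the matching is switched along that path, or along an even alternating path from a root to $v$. The new matching is tight and respects the dual.
\end{enumerate}
\end{lemma}

The next lemma is the procedure {\sc SearchOne} of~\cite[Section 2]{DPS18}, which is based on~\cite{GT91}. We have shifted the weights by $2\varepsilon$.

\begin{lemma}[\cite{GT91,DPS18}]\label{lem:phase}
Let the weights be multiples of $2\varepsilon$, and let the values of a feasible dual be multiples of $\varepsilon$. Let its sets belong to a nested family of blossoms that are matched along their certificates. Suppose that matched edges have slack at most $2\varepsilon$, that certificate edges have slack $0$ or $2\varepsilon$, and that the roots are free vertices whose $y$-values are congruent modulo $2\varepsilon$. Call an edge {\em usable} if it is in a certificate, or unmatched with slack $0$, or matched with slack $2\varepsilon$.

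In $\OO(m)$-time we can augment along some usable paths that start at roots, and then change the dual as in Lemma~\ref{lem:search} during time $\varepsilon$, so that all these hypotheses still hold. The roots that remain free are outer, no other free vertex is labelled, and every labelled vertex is reached from these roots by a usable alternating path.
\end{lemma}

\section{Keeping the dual feasible}\label{sec:guard}

This section is about a game in which no matching appears. Let $\mu\ge\gamma$ and $\eta$ be powers of two, and let $T\le2^{\lambda/2}$.

\begin{definition}
The game starts from a feasible dual and lasts $T$ steps. In each step, the {\em guard} relaxes the dual and names a set $H$ of edges. An adversary, who sees all past random choices, then replaces the dual by any other one such that no slack falls by more than $\mu$, and the slack of each $e\in H$ falls by at most $\eta\sigma(e)$.
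\end{definition}

We shall prove that the guard can keep the dual feasible in $\Ot(m+nT)$-time, with relaxations of total cost $\Ot(n\mu)$ (Proposition~\ref{prop:guard}). We begin with two lemmata.

\begin{lemma}\label{lem:stretch}
Let a graph undergo edge deletions and vertex splittings, and let it end with at most $\nu$ vertices. Let $R>2\log_{3/2}\nu$ be an integer. At some moments we are given an edge set $S_i$ and a matching $N_i\subseteq S_i$, such that the ends of each edge of $N_i$ are at distance more than $2R$ in the current graph minus $S_i$. If every edge is in at most $L$ of the sets $S_i$, then $\sum_i|N_i|=\OO(LR\nu\log\nu)$.
\end{lemma}

\begin{proof}
Select each index $i$ independently with probability $1/(2L)$. Consider a second graph that undergoes the same changes, and from which we also delete $S_i$ whenever $i$ is selected. Give each vertex $x$ a weight $\omega(x)$ equal to the number of final vertices that descend from it. Let $b_x(r)$ be the weight of the ball of radius $r$ around $x$ in the second graph, and let
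$$\Phi=\sum_x\omega(x)\sum_{r=0}^R\log_2b_x(r).$$
Then $0\le\Phi\le(R+1)\nu\log_2\nu$, and neither a deletion nor a splitting increases $\Phi$.

Let $i$ be selected, and let $xx'\in N_i$ be still present, which has conditional probability at least $1/2$. Consider the balls just after the deletion of $S_i$. Those around $x$ and $x'$ are disjoint up to radius $R$. Each of the two sequences of weights grows by a factor more than $3/2$ at most $\log_{3/2}\nu$ times. So there is an $r<R$ with $b_x(r+1)\le\frac32b_x(r)$ and $b_{x'}(r+1)\le\frac32b_{x'}(r)$. Say $b_x(r)\le b_{x'}(r)$. Before the deletion, the ball of radius $r+1$ around $x$ had weight at least $b_x(r)+b_{x'}(r)\ge\frac43b_x(r+1)$. Hence the contribution of $x$ to $\Phi$ falls by at least $\log_2(4/3)$. Distinct edges of $N_i$ give distinct vertices $x$. Taking expectations, $\Phi$ falls by $\Omega(\sum_i|N_i|/L)$.
\end{proof}

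A {\em class} is a number $s=2\lambda^{12}\mu\cdot2^i$, $i\ge0$, up to the first such number that is at least $T\mu$. There are at most $\lambda$ classes. With class $s$ we associate
$$a=s/\lambda^{12},\qquad\beta=\lambda^5a,\qquad\theta=\lambda^{10}a,\qquad t=s/\mu.$$
A {\em request} of class $s$ is a pair $(e,g)$ with $g\le5s$, made by the guard at a moment when $\sigma(e)\ge g+a$.

\begin{lemma}\label{lem:protect}
Let $\eta T\le1/(12\lambda^{12})$. We can choose the sets $H$ so that, after every request $(e,g)$, we have $\sigma(e)\ge g$ until the end of the game. If each class makes $\Ot(nt)$ requests in expectation and $\Ot(m)$ in the worst case, then this takes expected $\Ot(nT)$-time.
\end{lemma}

\begin{proof}
For each request, draw $\xi$ uniformly from $\{1,\ldots,J\}$, where $J=a/(2\mu)$. At step $i$, the {\em room} of the request is
$$\sigma(e)-(g+a/2+\xi\mu-6\eta s\,i).$$
It is nonnegative when the request is made. Let $H$ consist of the edges that have a request of room less than $\mu$. Such an edge has slack at most $6s$, so it loses at most $6\eta s$, and the room of that request does not decrease. Any room decreases by at most $\mu$ in a step. So rooms stay nonnegative, and $\sigma(e)\ge g$ because $6\eta sT\le a/2$.

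We claim that, at a given step and for a given integer $r\ge1$, the expected number of requests with room less than $r\mu$ is $\Ot(nr)$. The requests with $\xi>J-r$ number $\sum_s\Ot(nt)\,r/J=\Ot(nr)$ in expectation. For the others, fix a candidate for the dual at this step. Call a request {\em bad} if its room for this candidate is negative, and {\em near} if its room is in $[0,r\mu)$ and $\xi\le J-r$. Conditionally on the past, a new request is near with probability at most $r/J$. If this probability is positive, then the value $\xi=J$ makes the request bad. Hence the probability that $j$ requests are near and none is bad is at most $(r/(r+1))^j$. There are $2^{\Ot(n)}$ candidates, and the actual dual has no bad request. A union bound, with $j=\Ot(nr)$, proves the claim.

To compute $H$, keep lists ${\cal L}_0,\ldots,{\cal L}_{\lceil\log_2T\rceil}$, and one more list with all the requests. A new request is added to every list. Every $2^j$ steps, from the largest $j$ downwards, rebuild ${\cal L}_j$ by selecting from the next list the requests of room less than $2^j\mu$. None is missed, because a room falls by at most $2^j\mu$ in $2^j$ steps. So ${\cal L}_0$ gives $H$. By the claim, a rebuild of ${\cal L}_j$ reads $\Ot(n2^j)$ requests in expectation, besides the new ones, and there are $\Ot(nT)$ requests in all. A slack is evaluated with~\eqref{eq:tree} in $\Ot(1)$-time, after $\Ot(n)$ preprocessing per step.
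\end{proof}

\subsection*{Description of the guard}

\paragraph{\sc Copies and clusters.}
Give each edge a left end and a right end. Each vertex is represented by left and right {\em copies}, and each end of an edge is attached to a copy of the corresponding side. Initially, there are at most $4n$ copies, each carrying at most $D=\lceil m/n\rceil$ edges. A copy may later be split into two copies that share its edges. The copies are common to all classes.

Class $s$ has an edge set $E_s$, which is initially $E$ and only shrinks. It also has a partition of the copies into {\em clusters}, initially trivial, such that every edge of $E_s$ lies inside a cluster. When a copy is split, its two halves take its place and inherit its data in every class. Everything below refers to one class $s$, unless stated otherwise.

\paragraph{\sc Prices.}
Each cluster has a {\em centre} $c$, which is a node of $\cal T$. The {\em price} of a copy $x$ of this cluster is $p_x=\hat y_x-d(c,x)$. Each copy also has a {\em stored price} $\pi_x$. For $e=xx'\in E_s$, let
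$$\hat\sigma(e)=p_x+p_{x'}-w(e),\qquad\tilde\sigma(e)=\pi_x+\pi_{x'}-w(e).$$
By~\eqref{eq:tree}, $\sigma(e)-\hat\sigma(e)$ is twice the length of the common part of the paths from $c$ to $x$ and to $x'$. In particular $\hat\sigma\le\sigma$. We call $e$ {\em internal} if $\sigma(e)-\hat\sigma(e)\ge2\beta$. The {\em deviation} $q_x$ is $p_x-\pi_x$ for a left copy and $\pi_x-p_x$ for a right copy. Thus $\hat\sigma(e)-\tilde\sigma(e)=q_x-q_{x'}$, where $x$ is the left end.

\paragraph{\sc Events.}
An {\em event} is given by a cluster $C$, a width $h$, and a function $F\ge0$ on $C$ that is positive on at most $\frac34|C|$ copies and is at least $\lambda^4h$ somewhere. It proceeds as follows.
\begin{enumerate}
\item Choose an integer $0\le i<\lambda^4$ such that $U=\{F>ih\}$ and $U'=\{F\ge(i+1)h\}$ satisfy $|U\setminus U'|\le|U|/\lambda^3$. It exists, since otherwise the last set $U'$ would have fewer than $(1-\lambda^{-3})^{\lambda^4}|C|<1$ elements. Let $f=\min\{h,\max\{0,F-ih\}\}$.
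\item The edges of $E_s$ with an end in $U$ are {\em scanned}. Such an edge $xx'$ is {\em stretched} if $|f(x)-f(x')|\ge4h/\lambda$. Compute a maximal matching $N$ among those that join $U'$ to $C\setminus U$.
\item Apply $f$, in one of the two ways given below, and update the levels of the scanned edges.
\item If $|N|<|U|/\lambda^3$, then {\em divide} $C$. Let $Z=(U\setminus U')\cup V(N)$. Split every copy of $Z$ in two: the first half gets its edges to $U\setminus Z$, and the second half gets all its other edges. Replace $C$ by two clusters. The first consists of $U\setminus Z$ and the first halves, and the second of all the rest.
\end{enumerate}
By the maximality of $N$, no edge of $E_s$ joins the two new clusters. Each of them has at least $|U|/3$ copies, and $|Z|\le3|U|/\lambda^3$.

\paragraph{\sc Checks.}
At the start of each step, the guard performs a {\em check} in three parts. Each part is completed for all classes before the next one begins.
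\begin{itemize}
\item{\bf Part 1.} For each cluster $C$, choose a centre $c$ such that every component of ${\cal T}-c$ holds at most half of $C$. A copy lies {\em beyond} a node $b$ if its path from $c$ goes through $b$. For each $b$ in turn, while $d(c,b)\ge\beta$ and more than $t$ copies of $C$ lie beyond $b$, run a {\em liquidation event}. Here $h=\lambda a$, and $F(x)$ is the length of the common part of the paths from $c$ to $x$ and to $b$. To apply $f$, liquidate the piece of the path from $c$ to $b$ between the distances $ih$ and $(i+1)h$. This costs $h$, and raises the slack of each edge $xx'$ in $C$ by $|f(x)-f(x')|$.

After a division, treat the first new cluster afresh. Continue with the second one and the same centre, unless it has fewer than two thirds of the copies present when this centre was chosen. In that case, treat it afresh too.

\item{\bf Part 2.} Compute the prices. While some copy of a cluster has $\chi\cdot(q_x-\bar q)\ge\theta$, where $\bar q$ is a median of $q$ on the cluster and $\chi=\pm1$, run a {\em price event}. Here $h=\lambda\beta$ and $F=\max\{0,\chi(q-\bar q)\}$. To apply $f$, change the stored prices so that $q$ becomes $q-\chi f$. After a division, both clusters keep the centre.

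\item{\bf Part 3.} Apply rule (L4) below in every class. Then anchor the edges that left some $E_s$ during this check.
\end{itemize}

\paragraph{\sc Levels.}
Each $e\in E_s$ has a {\em level} $g_e$, initially $-a$, and a {\em rate}, initially $1/D$. Whenever the rate is set, we toss a coin, and with probability $\min\{1,\text{rate}\}$ the edge is {\em sampled} from then on. For a sampled edge, we make the request $(e,g_e)$ after the toss and after each increase of $g_e$. The rules are as follows.
\begin{itemize}
\item[(L1)] If a liquidation event stretches $e$, then $g_e$ rises by $a$.
\item[(L2)] If a price event raises $\tilde\sigma(e)$, then $g_e$ becomes $\max\{g_e,\,a\lfloor\tilde\sigma(e)/a\rfloor-a\}$.
\item[(L3)] If a price event lowers $\tilde\sigma(e)$ to at most $g_e-2\beta$, then $e$ is {\em hit}.
\item[(L4)] An edge that was scanned in this class during the check is hit repeatedly, as long as it is in $E_s$ and $\tilde\sigma(e)<g_e-3\theta$.
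\end{itemize}
If an edge is hit while not sampled, then its level falls by $10\theta$ and its rate doubles. If it is hit while sampled, then it {\em retires}: it is removed from $E_s$, and we make the request $(e,s/2)$ if $\sigma(e)\ge0.6s$. So an edge is hit at most $\lambda$ times. An edge whose level reaches $5s$ {\em leaves} $E_s$, with no further request.

\paragraph{\sc Anchors.}
To {\em anchor} $e$, let $s$ be the largest number of the form $2\lambda^{12}\mu\cdot2^i$ with $s\le\sigma(e)$. We say that $e$ is anchored at $s$. If $s$ is a class, and either $e\notin E_s$ or $g_e<0.8s$, then we make the request $(e,s/2)$ in class $s$.

The first check differs in three ways. It starts by raising every $y_v$ by $\lambda^{12}\mu$. Its Part~2 only sets $\pi=p$ and applies the update of (L2) to all edges. In its Part~3, all edges count as scanned and all are anchored.

\subsection*{Analysis of the guard}

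\begin{lemma}\label{lem:inv}
The following hold in every class.
\begin{enumerate}
\item In Parts 2 and 3, each copy has at most $t$ internal edges in $E_s$.
\item Every $e\in E_s$ satisfies $\sigma(e)\ge g_e-6\theta$, and $\tilde\sigma(e)\le g_e+s/50$ once $\pi$ is defined. Every request satisfies the condition $\sigma(e)\ge g+a$.
\item An edge that retires is internal.
\item An edge anchored at $s$ keeps a slack of at least $s/2$ until the end of the game.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) While a centre is kept in Part~1, distances and numbers of copies beyond a node only decrease. So, when a cluster is finished, no node at distance at least $\beta$ from $c$ has more than $t$ copies beyond it. The other ends of the internal edges of $x$ are distinct, and they all lie beyond the first such node on the path to $x$. Later liquidations and splittings add no internal edge to a copy.

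(2) In a price event, both $\chi f$ and $q-\chi f$ are nondecreasing functions of $q$. Hence the new value of $\tilde\sigma(e)$ lies between its old value and $\hat\sigma(e)$. After Part~2, deviations in a cluster differ by less than $2\theta$, so $|\hat\sigma-\tilde\sigma|<2\theta$.

We argue by induction on time. At the end of a check, $\tilde\sigma(e)\ge g_e-3\theta$ by (L4), since $\tilde\sigma$ and $g$ have not changed on unscanned edges. Thus $\sigma(e)\ge g_e-5\theta$, and the adversary takes away at most $\mu\le\theta$. Rule (L1) raises $\sigma(e)$ by at least $4a$ and $g_e$ by $a$. It preserves the first inequality, and the new request of a sampled edge is valid because $\sigma(e)\ge g_e$ held before, by Lemma~\ref{lem:protect}. When (L2) raises $g_e$, we have $\sigma\ge\hat\sigma\ge\tilde\sigma\ge g_e+a$. After a hit that lowers $g_e$, we have $\sigma(e)\ge g_e+4\theta$. The remaining requests are valid by definition. Finally, (L2) leaves $\tilde\sigma<g_e+2a$, and all the hits together lower $g_e$ by at most $10\theta\lambda\le s/100$.

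(3) A hit by (L3) has $\hat\sigma\le\tilde\sigma\le g_e-2\beta$. A hit by (L4) has $\hat\sigma<g_e-\theta\le g_e-2\beta$. A sampled edge has $\sigma\ge g_e$.

(4) We use downward induction on $s$. If $s$ exceeds all the classes, then $s\ge2T\mu$ and the claim is clear. It is also clear if a request is made. Otherwise $e\in E_s$ and $g_e\ge0.8s$. By (2), its slack stays above $0.7s$ while it is in $E_s$. If it retires, then the request $(e,s/2)$ is made. If it leaves, then its slack is at least $5s-6\theta\ge4s$, and it is anchored at $4s$ or above in the same check.
\end{proof}

\begin{lemma}\label{lem:events}
There are never more than $8n$ copies. The sum of $|U|$ over all events is at most $\kappa_0n$, where $\kappa_0=\lambda^{\OO(1)}$ depends neither on $T$ nor on the random choices.
\end{lemma}

\begin{proof}
Let $\nu$ be the current number of copies. In one class, consider $\sum_C|C|\log_2|C|$. Each copy, initial or created later, adds at most $\lambda$ to this sum, and a division subtracts at least $|U|/3$. So the events that divide a cluster have $\sum|U|\le3\lambda\nu$ in each class. Altogether they create at most $\lambda\cdot3\lambda\nu\cdot3/\lambda^3\le\nu/2$ copies. Hence $\nu\le8n$.

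Next, an edge is stretched at most $L=\lambda^{\OO(1)}$ times in a class. Indeed, its level stays in $[-s,5s)$ and rises by at least $a$ at a time, so it changes $\OO(s/a)$ times. This accounts for the liquidation events. Consider a period in which the edge is not hit and its level $g$ is constant, and let $I=[g-2\beta,g+2a]$. By (L2) and (L3), every increase of $\tilde\sigma$ in this period ends below the top of $I$, and every decrease ends above the bottom of $I$. So the distance from $\tilde\sigma$ to $I$ never grows. A stretch moves $\tilde\sigma$ by at least $4\beta$, and $I$ has length at most $3\beta$, so each stretch reduces this distance by at least $\beta$. The distance is $\OO(s)$: we have $\tilde\sigma\le6s$ by Lemma~\ref{lem:inv}, and $\tilde\sigma\ge-2s$ after the first check, because a decrease that ends below $-s$ causes a hit and has size at most $\lambda\beta$. Thus a period has $\OO(s/\beta)$ stretches.

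Apply Lemma~\ref{lem:stretch} to the graph formed by $E_s$ on the copies, with the stretched edges as $S_i$ and $N$ as $N_i$. The function $f$ differs by $h$ between the ends of an edge of $N$, and by less than $4h/\lambda$ along an edge that is not stretched. So $R=\lambda/8$ is suitable, and $\sum|N|\le n\lambda^{\OO(1)}$. Every event that does not divide its cluster has $|U|\le\lambda^3|N|$.
\end{proof}

\begin{lemma}\label{lem:requests}
Class $s$ makes $\Ot(nt)$ requests in expectation, and $\Ot(m)$ in the worst case.
\end{lemma}

\begin{proof}
The second bound holds because each edge has $\Ot(1)$ level changes and is anchored at most $\lambda+1$ times.

Call a copy {\em touched} in a check if this is the first check, or if it descends from a copy that belonged to a set $U$, in any class, during this check. By Lemma~\ref{lem:events}, the numbers of touched copies sum to $\Ot(n)$. An edge that retires is internal and has a touched end. By Lemma~\ref{lem:inv}, there are $\Ot(nt)$ retirements.

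Consider a request made when $e$ is anchored at $s$. The edge has not left $E_s$, for otherwise its slack would be at least $2s$ by Lemma~\ref{lem:inv}. So either it has retired, or $g_e<0.8s$. In the latter case $\hat\sigma<\tilde\sigma+2\theta<0.9s$ and $\sigma\ge s$, so $e$ is internal, and it has a touched end. Hence there are $\Ot(nt)$ such requests.

It remains to count the sampled edges, each of which makes $\Ot(1)$ requests. Define the {\em transcript} of class $s$ to consist of:
\begin{itemize}
\item the events of all classes, each with its check, class, type and sign, the set $U$, the values of $f$ on $U$, and the set $Z$ if there is a division;
\item the initial stored prices of class $s$;
\item the edges that retire in class $s$, each with the number of the hit that retires it.
\end{itemize}
The transcript can always be written with $b=\Ot(nt)$ bits, where we take $b\ge\lambda n$. Without any further knowledge of the coins, it determines the copies, the set $E_s$, the values $\tilde\sigma$, the levels, the rates and the hits at all times.

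Suppose that the coins are tossed in advance, one for each edge and each rate. Let $P$ be the sum of the rates at the hits that are not retirements. Each of these hits requires a different coin to have failed. So a fixed transcript occurs with probability at most $e^{-P}$. By a union bound, $P\le2b$ except with probability $2^be^{-2b}$, and always $P\le2m$. Hence $\mathbb E[P]=\OO(b)$. The expected number of successful tosses is at most the expected sum of the rates of all the tosses made, which is $m/D+2\mathbb E[P]=\Ot(nt)$.
\end{proof}

We can now conclude the analysis.

\begin{proposition}\label{prop:guard}
There is a power of two $\kappa=\lambda^{\OO(1)}$, independent of $T$, such that the following holds whenever $\eta T\le1/\kappa$. The guard keeps the dual feasible, and its relaxations cost at most $\kappa n\mu$ in total. Its running time, which also bounds $\sum|H|$, is $\Ot(m+nT)$ in expectation.
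\end{proposition}

\begin{proof}
Every edge is anchored in the first check, so feasibility follows from Lemma~\ref{lem:inv}. The initial increase of $y$ costs $\lambda^{12}n\mu$. A liquidation event costs $h\le s=t\mu<|U|\mu$, so all of them cost at most $\kappa_0n\mu$. The requests are handled by Lemmas~\ref{lem:protect} and~\ref{lem:requests}.

During a check, we keep the shape of $\cal T$ fixed and store its lengths in a prefix-sum structure over an Euler tour. Each cluster is stored in a search tree, ordered by this tour in Part~1 and by $q$ in Part~2. Setting this up costs $\Ot(n)$ per check. Distances, points at a given distance along a path, medians, and the sizes of the sets $\{F>ih\}$ and $\{F\ge ih\}$ are then available in $\Ot(1)$-time. In Part~1 it suffices to try the $\OO(|C|)$ nodes $b$ where a copy lies or where two paths to copies branch. Treating a cluster afresh after a division is paid for by the sets $U$ of the divisions that produced it. A liquidation reduces to zero all but two of the tree edges that it shortens, which amounts to $\OO(n)$ edges per check. The rest of an event takes $\Ot(D|U|)$-time. By Lemma~\ref{lem:events}, the total is $\Ot(m+nT)$.
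\end{proof}

\section{The algorithm}\label{sec:algo}

We describe a recursive procedure {\sc Solve}$(G,w,\delta)$ that returns a state with no active vertex and with error at most $\delta$. From now on $n$ and $m$ refer to the current call. Let $K=\lambda^5$. A set is {\em large} if it has more than $n/K$ vertices. Since we shall often change the weights, we first need to make a dual structured again.

\subsection*{Restoring the blossoms}

\begin{lemma}\label{lem:restore}
Let $M$ be a matching of tight edges that respects a feasible dual, in a graph with $m'$ edges, and let $0<\rho\le\infty$. In $\Ot(n+m')$-time we can make the dual structured, by a sequence of operations with the following properties.
\begin{enumerate}
\item An operation may first add {\em virtual} edges of slack $3\rho$ (none if $\rho=\infty$). It keeps the dual feasible, keeps $\val$, lowers no $y_v$, and creates sets only inside existing sets.
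\item The matching $M$ stays tight and respects the dual, and $y$ is unchanged on its free vertices.
\item The load of every pair of vertices falls by $\OO(\rho\log^2n)$ in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Property~2 follows from Property~1. Indeed, the left side of~\eqref{eq:id} for $M$ is constant, the sum over the free vertices cannot decrease, and the other terms are nonnegative and initially zero.

Decompose the laminar family into heavy paths, by linking each set to its largest child set. Each vertex lies in the top set of $\OO(\log n)$ paths. We treat the paths bottom-up, so that all the other sets inside the top set of the current path are already blossoms. Choose a vertex $r$ in the bottom set. The {\em walls} are $C_0=\{r\}$ and the sets $C_1\subset\dots\subset C_j$ of the path that still have a positive value. We give $C_0$ an infinite value; liquidating it just raises $y_r$. The {\em shells} are the sets $C_i\setminus C_{i-1}$.

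A shell has even size. At most one of its vertices is matched by $M$ into $C_{i-1}$, and at most one is not matched inside $C_i$. So the restriction of $M$ to a shell leaves zero or two free vertices. A shell is {\em closed} if we know a tight perfect matching of it that respects the blossoms inside it. Otherwise it is {\em open}, and we use the restriction of $M$.

\smallskip\noindent{\bf Growing an open shell $S$.}
Its {\em region} consists of $S$ and of the consecutive closed shells on both sides of it. Let $\varphi(v)$ be the total value of the walls that separate $v$ from $S$. On each side of $S$, add up the values of the walls that bound shells of the region. The time limit is the smaller of the two sums. Add a virtual edge between the two free vertices of $S$. Temporarily liquidate all the walls interior to the region, and run a search on the region from these two vertices, with the matchings of its shells and without lower bounds. Let $\tau$ be its duration. The virtual edge gives $\tau\le3\rho/2$. Finally, undo the temporary liquidations, and liquidate a total of exactly $\tau$ on each side of $S$, nearest walls first.

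We claim that no vertex $v$ is labelled before time $\varphi(v)$. At the start of the search, each edge $uv$ of the region has slack at least $|\varphi(u)-\varphi(v)|$, and $\varphi$ is constant on blossoms and on matched edges. Consider the first vertex labelled too early, at time $\tau'<\varphi(v)$. By Lemma~\ref{lem:search}, there is then a tight edge $uv'$ with $u$ outer, $v'$ not labelled before, and $\varphi(v')=\varphi(v)$. But its slack has fallen by at most $\tau'-\varphi(u)<\varphi(v')-\varphi(u)$, a contradiction.

So a labelled vertex $u$ has $\varphi(u)\le\tau$, and the search lowers $y_u$ by at most $\tau-\varphi(u)$. The liquidations on the outer side raise $y_u$ by at least this much. No surviving wall separates two labelled vertices, so the family stays laminar. A pair of vertices of the region with $\varphi\le\tau$ ends with the load that it had at the end of the search, which is at most $2\tau\le3\rho$ below its original load. Any other pair has an unlabelled end $v$ with $\varphi(v)\ge\tau$. If its other end $u$ was labelled, then a total of at least $\tau-\varphi(u)$ is liquidated from walls that separate $u$ and $v$. Hence the load of this pair does not decrease. The search lowers $\val$ by $2\tau$ and the liquidations raise it by $2\tau$. This proves Property~1.

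If the search finds an augmenting path before the time limit, then the enlarged shell is closed. Otherwise it merges with a neighbouring open shell, or it disappears with the top wall. In all cases the number of open shells decreases. In one {\em round} we grow the first, third, fifth, \dots\ open shells. Their regions are disjoint and use different walls. So after $\OO(\log n)$ rounds all shells are closed.

\smallskip\noindent{\bf The last operation.}
If a wall other than $C_0$ remains, then the matchings of the shells cover $C_j\setminus\{r\}$. Let $\varphi(v)$ be the total value of the walls $C_1,\ldots,C_j$ that do not contain $v$, and let $\tau$ be the total value of all of them. Add a virtual edge from $r$ to every other vertex of $C_j$. Liquidate $C_1,\ldots,C_j$ completely, and run a search on $C_j$ from the single root $r$ during time $\tau$. It cannot augment. The same argument as above proves Property~1, and no load of a pair with an end outside $C_j$ decreases. All the sets inside the former top set are now blossoms.

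It remains to bound the loss of a pair $uv$ inside $C_j$, where $\varphi(u)\le\varphi(v)$. The liquidation raises its load by $\varphi(v)-\varphi(u)$, which covers its loss up to time $\varphi(v)$. The virtual edge $ru$ starts the search with slack $3\rho+\varphi(u)$. Its slack never rises, and it falls at rate $1$ until time $\varphi(u)$. So it falls by at most $3\rho$ afterwards, and the same holds for $rv$. Since $r$ is always outer, the load of $uv$ never falls faster than the loads of $ru$ and $rv$ together. Thus $uv$ loses at most $6\rho$.

\smallskip
A pair loses $\OO(\rho)$ in each of $\OO(\log n)$ rounds of $\OO(\log n)$ paths, which is Property~3. A round takes quasi linear time in the number of vertices of the top set and their degrees. We add $\OO(n\log n)$ virtual edges, and we need $\OO(\log^2n)$ more bits.
\end{proof}

\subsection*{Augmenting on a subgraph and on the whole graph}

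The next lemma provides the moves of the adversary in Section~\ref{sec:guard}.

\begin{lemma}\label{lem:step}
Let a state with $A\ne\emptyset$ be given, with an edge set $H$ and powers of two $\eta\le1$ and $\rho$. In $\Ot(n+|H|)$-time we can compute a new dual, a matching $M'$ that respects it, and a set $A'\subseteq A$ of vertices free in $M'$, such that:
\begin{enumerate}
\item No slack falls by more than $\lambda^2\rho$, and the slack of each $e\in H$ falls by at most $\eta\sigma(e)$.
\item Either $A'=A$, the error does not rise, and $\val$ falls by $|A|\rho$; or $A'\ne A$, the error rises by at most $2(1-\eta)\rho/\eta$, and $\val$ does not rise.
\item If there was no large set, then the large sets now have total value at most $K\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the graph $H\cup M$ with {\em local} weights. Raise the weight of each $e\in M$ by $\sigma(e)$, and the weight of each other edge by $(1-\eta)\sigma(e)$. So $M$ is locally tight, and the other edges have local slack $\eta\sigma(e)$. Let $\ell_v=y_v$ for inactive free vertices, and $\ell_v=(1-\eta)y_v$ for all the others. Apply Lemma~\ref{lem:restore}. Then run a search from the roots $A$, with these lower bounds and with time limit $\rho$. Let $M'$ be the resulting matching. Obtain $A'$ from $A$ by removing the one or two roots at the ends of the switched path, if there is one.

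Property~1 follows from local feasibility and Lemma~\ref{lem:restore}. Lemma~\ref{lem:restore} creates no large set, and fewer than $K$ large sets are outer at a time, which gives Property~3. If the search lasts for time $\tau$, then $\val$ falls by $|A|\tau$.

For a dual, let $X$ be the right side of~\eqref{eq:id} for $M'$ and the local weights, where we omit the vertices of $A'$ and replace $y_v$ by $y_v-\ell_v$ for the other free vertices. By~\eqref{eq:id}, $X$ equals $\val-y(A')$ plus a constant. It is zero at the end. It falls by $\tau(|A|-|A'|)$ during the search, and it is constant during Lemma~\ref{lem:restore}. So $X=\tau(|A|-|A'|)\le2\rho$ throughout Lemma~\ref{lem:restore}.

It follows that $M'$ has no virtual edge. Otherwise, when the last of its virtual edges was added, all the terms of $X$ were nonnegative and one of them was $3\rho$. Now let $Y$ be the sum of the initial values $\sigma(e)$ over $M'\setminus M$, and of the initial values $y_v$ over the new inactive free vertices. Evaluating $X$ at the initial dual gives $\eta Y\le\tau(|A|-|A'|)$. At the end, the edges of $M'$ are locally tight and the inactive free vertices have $y_v=\ell_v$. So the error rises by at most $(1-\eta)Y$, which proves Property~2.
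\end{proof}

\begin{lemma}\label{lem:many}
Let a state of error $\Gamma$ be given, in which every free vertex is active and no set is large. Let $\varepsilon\ge\gamma$ be a power of two and let $j\ge1$. In $\Ot(jm)$-time we can compute a state with error at most $\Gamma+7n\varepsilon$, whose large sets have total value at most $Kj\varepsilon$, and whose active set $A'$ and value $\val'$ satisfy
$$\val'\le\val+\Gamma+9n\varepsilon-|A'|j\varepsilon.$$
\end{lemma}

\begin{proof}
Raise the weights of the matched edges to make them tight; the total increase is $\Gamma$. Apply Lemma~\ref{lem:restore} with $\rho=\infty$, rematch the blossoms along their certificates, and round the dual to $2\varepsilon$. Raise the weights again, making the matched edges and the certificate edges tight, and rounding the other weights up to multiples of $2\varepsilon$. This adds at most $8\varepsilon$ to each weight and keeps the dual feasible.

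Apply Lemma~\ref{lem:phase} $j$ times, with the active vertices as roots. Before each application, attach to every vertex $v$ a new free vertex $v^*$ with $y_{v^*}=0$, by an edge of weight zero, and remove these vertices afterwards. The vertex $v^*$ is never labelled: either it stays free, or its only edge has just been matched with slack zero and is not usable. So $y_v$ stays nonnegative. If $v$ gets matched with $v^*$, then it becomes an inactive free vertex with $y_v\le2\varepsilon$, and this value does not change while $v$ stays free.

For the original weights, the final error is at most $\Gamma+10\varepsilon\cdot n/2+2\varepsilon n$. Each application adds at most $K\varepsilon$ to the large sets. Let $y$ and $y'$ be the initial and final values, and let $M'$ be the final matching. We have $y'_v\le y_v+2\varepsilon-j\varepsilon$ on $A'$. By~\eqref{eq:id} for the initial dual, $w(M')\le\val-y(A')$. The last claim now follows from~\eqref{eq:state} for the final state.
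\end{proof}

\subsection*{Halving the error}

\begin{proposition}\label{prop:scale}
Let $\sqrt m\ge8K\lambda$, and let $\Delta\ge2^{-\lambda^2/10}$ be a power of two. Suppose we are given a state with no active vertex, no large set, and error at most $\Delta$. We can delete $\Ot(n/\sqrt m)$ vertices and obtain a state of the same kind on the remaining graph, with error at most $\Delta/2$. This takes expected $\Ot(n\sqrt m)$-time, plus calls to {\sc Solve} with $\delta=\Delta/(\lambda n)$ on disjoint induced subgraphs of order at most $n/K$.
\end{proposition}

\begin{proof}
Let $\Lambda=\Delta/\lambda$. Initially $\val\le\OPT+\Delta$ by~\eqref{eq:state}. There are four stages.

\smallskip\noindent{\bf Stage 1: the old sets.}
For every maximal set $B$ of the dual, call {\sc Solve} on $G[B]$ with the weights $w(uv)-y_u-y_v$. Add the returned vertex values to $y$, and replace the sets inside $B$ by the returned sets. The dual stays feasible. The old sets inside $B$, with zero vertex values, form a feasible dual of the subproblem. So $\val$ rises by at most $\delta$ for each $B$. Replace $M$ by the union of the returned matchings, and make all free vertices active. Now $\Gamma\le\Lambda$ and $\val\le\OPT+\Delta+\Lambda$.

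\smallskip\noindent{\bf Stage 2: many active vertices.}
Apply Lemma~\ref{lem:many} with $j=4\lambda\lceil n/\sqrt m\rceil$, and with $\varepsilon$ equal to $\Lambda/n$ rounded down to a power of two. This takes $\Ot(n\sqrt m)$-time. Since $\val'\ge\OPT$, we get $|A|j\varepsilon\le\Delta+11\Lambda\le2\Delta$, and hence $|A|\le\sqrt m$. Liquidate the large sets, at a cost of at most $Kj\varepsilon\le8K\Delta/\sqrt m\le\Lambda$. Now $\Gamma\le9\Lambda$ and $\val\le\OPT+2\Delta$.

\smallskip\noindent{\bf Stage 3: few active vertices.}
Let $k_0$ and $T$ be $K\lambda^2n/\sqrt m$ and $\kappa\lambda^4\sqrt m$, both rounded up to powers of two. Let
$$\eta=\frac1{\kappa T},\qquad\mu=\frac{\lambda^2\eta\Lambda}{k_0}.$$
We play the game of Section~\ref{sec:guard} repeatedly, each time with a new guard, and we stop as soon as $|A|\le k_0$. In each step, we apply Lemma~\ref{lem:step} to the set $H$ named by the guard, with $\rho=\eta\Lambda/k$, where $k$ is $|A|$ rounded up to a power of two. We then liquidate the large sets and round the dual to $\gamma$. This is a legal move because $\lambda^2\rho\le\mu$. By Proposition~\ref{prop:guard}, the dual stays feasible.

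In one game, the relaxations of the guard cost at most $\kappa n\mu\le T\eta\Lambda/\lambda^2$. In each step, the large sets cost at most $K\rho\le\eta\Lambda/\lambda^2$, and the rounding costs at most $2n\gamma\le\eta\Lambda/\lambda^2$. So all the relaxations of a game cost at most $3\Lambda/(\kappa\lambda^2)$.

At most $\sqrt m\le T/2$ steps shrink $A$. Each of the others lowers $\val$ by $|A|\rho\ge\eta\Lambda/2$. So a complete game lowers $\val$ by at least $\Lambda/(4\kappa)-3\Lambda/(\kappa\lambda^2)\ge\Lambda/(5\kappa)$. As $\val\ge\OPT$, there are at most $10\kappa\lambda$ complete games. Each game takes expected $\Ot(m+nT)=\Ot(n\sqrt m)$-time.

The relaxations of all the games raise the error by at most $33\Lambda/\lambda\le\Lambda$. A step that shrinks $A$ raises it by at most $2\Lambda/|A|$, and these steps have distinct values of $|A|$. So the final error is at most $10\Lambda+2\Lambda(1+\ln n)\le\Delta/2$.

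\smallskip\noindent{\bf Stage 4: the last active vertices.}
For each active vertex $r$, liquidate the sets that contain $r$, and delete $r$. All the other vertices of such a set are matched inside it. So the error does not change.
\end{proof}

\subsection*{Main result}

It remains to put the scales together.

\begin{theorem}\label{thm:main}
For every graph with $n$ vertices, $m$ edges and integer weights of absolute value at most $W$, we can solve {\sc Maximum-Weight Matching} in expected $\OO(n\sqrt m\log^{\OO(1)}(nW))$-time. The output is always correct.
\end{theorem}

\begin{proof}
We first describe {\sc Solve}$(G,w,\delta)$. Let $W'\ge1$ be the least power of two that bounds the absolute values of the weights. If $\sqrt m<8K\lambda$, then delete all the vertices. Otherwise, start from the empty matching and $y_v=W'$, whose error is $nW'$. Apply Proposition~\ref{prop:scale} repeatedly, halving $\Delta$ each time, until $\Delta\le\delta/2$. We keep the original values of $n$ and $m$ as parameters throughout.

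Then reinsert the deleted vertices one at a time. Give the new vertex $r$ the value $y_r=W'$, which is feasible, and make it the only active vertex. Apply Lemma~\ref{lem:step} with all the current edges as $H$, with $\eta=1$ and $\rho=2W'$, and round to $\gamma$. The dual stays feasible. The search ends before its time limit, since $y_r$ reaches $\ell_r=0$ at time $W'$. So $A$ becomes empty, and only the rounding raises the error. The final error is at most $\delta/2+2n^2\gamma\le\delta$.

We call {\sc Solve} on the input with $\delta=1/2$. By~\eqref{eq:state}, the returned matching has weight at least $\OPT-1/2$, so it is optimal.

The recursion has depth at most $\log_2n$. Dual values are at most $\val=\OO(nW')$. So each level multiplies $W'$ by $\OO(n)$ and divides $\delta$ by $\OO(\lambda n)$. Hence all numbers have $\OO(\lambda^2)$ bits, we always have $\Delta\ge2^{-\lambda^2/10}$, and every call has at most $\lambda^2$ scales.

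A call deletes $\Ot(n/\sqrt m)$ vertices, and each reinsertion takes $\Ot(m)$-time. So, apart from its recursive calls, it takes expected time at most $Qn\sqrt m$ for some $Q=\lambda^{\OO(1)}$. The recursive calls of one scale have parameters $n_i\le n/K$ and $m_i$, with $\sum n_i\le n$ and $\sum m_i\le2m$. By the Cauchy--Schwarz inequality,
$$\sum_i n_i\sqrt{m_i}\le\Bigl(\sum_i n_i^2\Bigr)^{1/2}\Bigl(\sum_i m_i\Bigr)^{1/2}\le n\sqrt m\cdot\sqrt{2/K}.$$
Since $\lambda^2\sqrt{2/K}\le1/2$, it follows by induction that the expected running time is at most $2Qn\sqrt m$.
\end{proof}

\begin{corollary}\label{cor:main}
Within the same expected time, we can compute a minimum-weight perfect matching, and a shortest path between two given vertices of an undirected graph with negative weights and no negative cycle.
\end{corollary}

\begin{proof}
For the first problem, use the weights $nW+1-w(e)$, for which a larger matching is always heavier. The second problem reduces to the first on a graph with $\OO(n)$ vertices and $\OO(m)$ edges, see~\cite[Section 9]{CGS15}.
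\end{proof}

\section{Open questions}\label{sec:ccl}

Our algorithm runs in quasi linear time only on dense graphs. The next target is the bound $\Ot(m+n^{3/2})$ that is known for bipartite graphs~\cite{BLN20}. The obstacle is the range of $k$ between $n/\sqrt m$ and $\sqrt n$, where the guard spends about $n^2/k$ time. One reason is that small blossoms are too numerous to be liquidated, so their edges must be watched one by one. A method for performing $k$ augmentations in $\Ot(m+nk)$-time would remove this obstacle. It would also be a natural tool for the question of~\cite{DP18} on sparse bounded split-width graphs, which we leave open.

We also do not know whether our bound extends to {\sc Maximum-Cost} $b$-{\sc Matching} with large capacities, since raising a value $y_v$ then costs $b_v$ times more. Finally, randomness is used only to bound the size of the sets $H$, and it would be interesting to remove it.

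\end{document}
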